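\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\TF}{{\rm TF}}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Fermions with many spin states]{Ground state energy of charged fermions with many spin states}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For positive and negative fermions of equal mass with $q$ spin states, the Lieb--Thirring proof of stability of matter bounds the binding energy per particle by a constant times $q^{2/3}$. We prove that the true order is $q^{2/5}$, as predicted in the theory of the electron--hole liquid, and we find the sharp asymptotics for large $q$, uniformly in the number of particles. In the thermodynamic limit the coefficient lies within $3.7\%$ of the predicted value.
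\end{abstract}

\maketitle

\section{Introduction and main results}

We study how the binding energy of Coulomb matter depends on the number of internal states of its constituents. There are $N=N_++N_-$ particles, of which $N_\pm$ have charge $e_j=\pm1$, and the Hamiltonian is
\begin{equation}
T+V\,,\qquad T=-\sum_{j=1}^N\Delta_j\,,\qquad V=\sum_{i<j}\frac{e_ie_j}{|x_i-x_j|}\,.
\end{equation}
Both species are fermions with $q$ spin states, so the Hilbert space is
$$
\bigwedge^{N_+}L^2(\R^3;\C^q)\otimes\bigwedge^{N_-}L^2(\R^3;\C^q)\,.
$$
We denote the bottom of the spectrum by $E_q(N_+,N_-)$ and write $\nu=2q$ throughout. This is the effective mass model of electrons and holes in a semiconductor, where $q$ counts both spin and valleys.

The following is known about the dependence on $q$. Stability of matter was proved by Dyson and Lenard \cite{DL}, and Lieb and Thirring \cite{LT} obtained
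$$
E_q(N_+,N_-)\geq -Cq^{2/3}N\,.
$$
Their proof discards the kinetic energy of one species. If that species is infinitely heavy, the exponent $2/3$ cannot be improved \cite{Li}.

At the other extreme, $q\geq N$, the Pauli principle imposes no restriction and the energy is that of the two-component charged Bose gas. In the neutral case it is of order $-N^{7/5}$ \cite{D,CLY}. Dyson's formula for the coefficient was proved by Lieb and Solovej \cite{LS} and Solovej \cite{So}. It involves Foldy's constant \cite{Fo},
\begin{equation}
I_0=\frac25\Big(\frac2\pi\Big)^{1/4}\frac{\Gamma(3/4)}{\Gamma(5/4)}\approx0.48305\,.
\end{equation}
Widely separated copies of Dyson's trial state have energy $-cq^{2/5}$ per particle. In the thermodynamic limit these results leave the exponent undetermined between $2/5$ and $2/3$.

In 1976 Andryushin, Babichenko, Keldysh, Onishchenko and Silin \cite{ABKOS} argued that electrons and holes with many valleys condense into a dense, self-bound liquid; see also \cite{K,CH}. In this theory a correlation energy $-I_0\rho^{1/4}$ per particle balances the Fermi energy. The resulting density is of order $q^{8/5}$, and the energy per particle is $\nu^{2/5}\eps_\TF$, where
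\begin{equation}\label{tf}
\eps_\TF=\min_{\rho>0}\big(K\rho^{2/3}-I_0\rho^{1/4}\big)=-\Big(\frac{5I_0}8\Big)^{8/5}(6\pi^2)^{-2/5}\approx-0.02876
\end{equation}
and $K=\frac35(6\pi^2)^{2/3}$. We know of no earlier proof of this prediction, even as to the exponent.

To state our main result we define, for an operator $\gamma\geq0$ on $L^2(\R^3)$ with density $\rho_\gamma(x)=\gamma(x,x)$,
\begin{equation}
\mathcal E[\gamma]=\tr(-\Delta)\gamma-I_0\int_{\R^3}\rho_\gamma^{5/4}\,dx\,,\qquad
J(m)=\inf\big\{\mathcal E[\gamma]:\ 0\leq\gamma\leq1\,,\ \tr\gamma\leq m\big\}\,.
\end{equation}
This is the nonlinear Schr\"odinger problem for orthonormal functions, studied by Gontier, Lewin and Nazar \cite{GLN}.

\begin{theorem}\label{main}
There is a universal constant $C$ such that, for all $q$ and $N_\pm$,
\begin{equation}\label{order}
E_q(N_+,N_-)\geq-C\min\{q,N\}^{2/5}N\,.
\end{equation}
If $\min\{q,N\}\to\infty$ and $|N_+-N_-|\leq1$, then
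\begin{equation}\label{sharp}
E_q(N_+,N_-)=(1+o(1))\,\nu^{7/5}J(N/\nu)\,.
\end{equation}
The lower bound in \eqref{sharp} holds without any condition on $N_+-N_-$.
\end{theorem}

No relation between $q$ and $N$ is assumed. For $N\leq\nu$ the right side of \eqref{sharp} is $(1+o(1))J(1)N^{7/5}$, which is Dyson's formula. The new part of the theorem is the range $N>\nu$, where the Pauli principle affects the leading order. We do not use the results of \cite{CLY,LS}.

The second theorem concerns the thermodynamic limit. Its proof is in the appendix.

\begin{theorem}\label{main2}
The limit $\eps_q=\lim_{n\to\infty}E_q(n,n)/(2n)$ exists, and
\begin{equation}
\lim_{q\to\infty}\nu^{-2/5}\eps_q=\eps_*\,,\qquad\text{where}\quad\eps_*=\inf_{m>0}\frac{J(m)}m\,.
\end{equation}
Moreover,
\begin{equation}\label{window}
\Big(\frac{9\sqrt{15}\,\pi}{100}\Big)^{2/5}\eps_\TF\leq\eps_*\leq\eps_\TF\,,
\end{equation}
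and the factor on the left is less than $1.037$.
\end{theorem}

We have not proved that $\eps_*=\eps_\TF$. The minimization defining $J$ allows density modulations on the scale of the Fermi wavelength, and we cannot exclude that these lower the energy slightly. Equality would follow at once from the conjecture of Lieb and Thirring \cite{LT2} that $\tr(-\Delta)\gamma\geq K\int\rho_\gamma^{5/3}$ for $0\leq\gamma\leq1$. Unequal masses are not treated here.

\begin{remark}
It is shown in \cite{GLN}, for a range of exponents containing $5/4$, that $J$ is concave between consecutive integers and that $J(D+D')<J(D)+J(D')$ for positive integers $D,D'$. Hence $\inf_{m\leq D}J(m)/m>\eps_*$ for every $D$. By Theorem \ref{main2} and Proposition \ref{lower} below, for fixed $D$ and all large $q$,
$$
\eps_q<E_q(N_+,N_-)/N\qquad\text{whenever}\quad1\leq N\leq D\nu\,.
$$
Thus bulk matter has lower energy than any gas of excitons, biexcitons or other complexes of at most $D\nu$ particles.
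\end{remark}

Our starting point is the work of Benguria, Frank and Lieb \cite{BFL} on neutral bosonic polarons. They exchange a nonlinear function of the density for a one-body potential, and they extract the correlation energy with Solovej's squeezed states \cite{So}. We use both devices. The squeezed states become available for fermions once all particles with the same charge and spin are regarded as a single composite boson. For the lower bound, the one-body potential is generated by a small random sample of the particles. Other borrowed ideas are credited where they occur.

\section{Proof of Theorem \ref{main}}

\subsection{Preliminaries}

The correlation energy will arise from the functions
\begin{equation}\label{b}
\begin{split}
\omega(M)&=\sqrt{M(M+1)}-M\,,\\
b(t,u)&=\max_{M\geq0}\big(u\,\omega(M)-tM\big)=\tfrac12\big(t+u-\sqrt{t^2+2tu}\big)\,,
\end{split}
\end{equation}
where $t>0$ and $u\geq0$. Both $b$ and $\partial_ub$ vanish at $u=0$, and
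\begin{equation}\label{bprop}
0\leq\partial_ub\leq\frac12\,,\qquad0\leq\partial_u^2b\leq\frac1{2t}\,,\qquad|\partial_tb|\leq\frac u{2t}\,.
\end{equation}
Foldy's integral (see, e.g., \cite[Sec.~2.2]{BFL}) reads
\begin{equation}\label{foldy}
\int_{\R^3}b\Big(k^2,\frac{4\pi\sigma}{k^2}\Big)\frac{dk}{(2\pi)^3}=I_0\,\sigma^{5/4}\,.
\end{equation}

We need three elementary facts.

(a) $E_q$ is subadditive, since compactly supported trial states can be moved far apart. As a single particle has energy zero, $E_q$ is non-positive and non-increasing in $N_\pm$.

(b) Divide the particles of each charge into at most $q$ groups, and take a spinless wave function that is antisymmetric within each group. Giving the groups of each charge different spin states and antisymmetrizing produces a fermionic state with the same energy. In particular, for $q\geq N$, $E_q$ is the infimum over wave functions without any symmetry.

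(c) In the definition of $J$ it suffices to use real $\gamma$ of finite rank with range in $C_c^\infty$. Indeed, we may pass to $(\gamma+\bar\gamma)/2$, truncate the spectral decomposition, and conjugate with a mollifier and a cutoff. It follows that $J$ is subadditive. A dilation shows that $J(m)<0$ for $m>0$, and that for $\lambda,s>0$,
\begin{equation}\label{scaling}
\inf\Big\{\tr(-\Delta)\gamma-I_0\int(\lambda\rho_\gamma)^{5/4}:\ 0\leq\gamma\leq s\,,\ \tr\gamma\leq N\Big\}=\lambda^2s^{7/5}J(N/s)\,.
\end{equation}
The left side is non-increasing in $s$ and constant for $s\geq N$. Therefore $J(m)\geq J(m')\geq(m'/m)^{7/5}J(m)$ for $m\leq m'$, so $J$ is continuous. By subadditivity $J(m)/m\to\eps_*$ as $m\to\infty$. The appendix shows, independently of this section, that $\eps_*$ is finite.

The theorem is a consequence of the following two bounds.

\begin{proposition}\label{lower}
For all $q$ and $N_\pm$,
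\begin{equation}\label{apriori}
T+V\geq\tfrac12T-C\nu^{2/5}N\,.
\end{equation}
For every $\delta>0$ there is a $q_\delta$ such that, for all $q\geq q_\delta$ and all $N_\pm$,
\begin{equation}\label{lowersharp}
E_q(N_+,N_-)\geq\nu^{7/5}J(N/\nu)-\delta\,\nu^{2/5}N\,.
\end{equation}
\end{proposition}

\begin{proposition}\label{upper}
If $q\to\infty$ and $N_\pm/q\to m\in(0,\infty)$, then
$$
\limsup\nu^{-7/5}E_q(N_+,N_-)\leq J(m)\,.
$$
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main} given these propositions]
If $q\geq N$, then by (b) and (c) neither $E_q$ nor $\nu^{7/5}J(N/\nu)$ changes when $q$ is replaced by $N$. So we may assume $q\leq N$, and \eqref{order} follows from \eqref{apriori}.

Put $m=N/\nu\geq1/2$. Then $J(m)\leq\lfloor2m\rfloor J(1/2)\leq mJ(1/2)$, so $\nu^{2/5}N\leq C\nu^{7/5}|J(m)|$. Hence \eqref{lowersharp} gives the lower bound in \eqref{sharp}.

For the upper bound we may pass to a sequence along which $m$ has a limit. If the limit is finite, we apply Proposition \ref{upper} and the continuity of $J$. If $m\to\infty$, we fix an integer $D$ and use (a) in the form
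$$
E_q(N_+,N_-)\leq\Big\lfloor\frac{\min\{N_+,N_-\}}{Dq}\Big\rfloor E_q(Dq,Dq)\,.
$$
Proposition \ref{upper} yields $\limsup E_q(N_+,N_-)/(\nu^{2/5}N)\leq J(D)/D$. As $D\to\infty$ the right side tends to $\eps_*=\lim J(m)/m$.
\end{proof}

\subsection{The lower bound}

\subsubsection{Introduction}

The correlations have wavelength $\nu^{-2/5}$, which is much shorter than the Fermi wavelength $\nu^{-1/5}$. As in \cite{LS}, we work in cubes of intermediate size and divide the kinetic energy into a high and a low momentum part. The high momenta produce Foldy's energy, whatever the statistics. The low momenta produce $\tr(-\Delta)\gamma$.

We do not expand the interaction around a condensate. Instead we use a commutator estimate in the tradition of Lieb and Yamazaki \cite{LYam}. In essence it is the uncertainty inequality of Pitaevskii and Stringari \cite{PS}.

\subsubsection{First step: a single mode}

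Let $\Omega$ be a cube of side $L$, let $n_\Omega$ be the number of particles in it, and let $T_\Omega$ be the quadratic form $\sum_j\int1_\Omega(x_j)|\nabla_j\Psi|^2$. A \emph{sector} consists of the wave functions for which a specified set of $n$ particles lies in $\Omega$ and all others lie outside. The forms associated with $\Omega$ below are diagonal with respect to the sectors, so they can be estimated one sector at a time. No symmetry of the wave function is needed in this step.

In a sector let $\sum'$ denote the sum over the particles in $\Omega$. Let $P$ be the projection in $L^2(\Omega)$ onto $\varphi_0=L^{-3/2}$, and put $n'=\sum'(1-P_j)$. Poincar\'e's inequality gives
\begin{equation}\label{gap}
n'\leq\pi^{-2}L^2\,T_\Omega\,.
\end{equation}
We write $\langle\cdot\rangle$ for the expectation in a normalized state. If $c$ is a bounded operator on $L^2(\Omega)$ and $\bar c=(\varphi_0,c\varphi_0)$, then $c-\bar c=(1-P)(c-\bar c)+P(c-\bar c)(1-P)$. By the Schwarz inequality,
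\begin{equation}\label{mean}
\Big|\Big\langle{\sum}'c_j\Big\rangle-n\bar c\Big|\leq4\|c\|\sqrt{n\langle n'\rangle}\,.
\end{equation}

\begin{lemma}\label{mode}
Let $w\in L^2(\Omega)$ be real, normalized and orthogonal to $\varphi_0$, and let $f$ be real and bounded on $\R^3$. Put
$$
n_w={\sum}'\big(|w\rangle\langle w|\big)_j\,,\qquad X=\sum_{j=1}^Ne_jf(x_j)\,,\qquad u=n\,(w,f\varphi_0)^2\,.
$$
Then, for every normalized $\Psi$ in the sector and every $t>0$,
$$
t\langle n_w\rangle+\tfrac12\langle X^2\rangle\geq\tfrac12u-b(t,u)-8\|f\|_\infty^2\sqrt{n\langle n'\rangle}\,.
$$
\end{lemma}

\begin{proof}
We may assume $n\geq1$. Let $B=n^{-1/2}\sum'e_j(|\varphi_0\rangle\langle w|)_j$ and $M=\langle n_w\rangle$. The Schwarz inequality gives $\|B\Psi\|^2\leq M$. Since $[B,B^*]\leq1$, we also have $\|B^*\Psi\|^2\leq M+1$. Hence
$$
|\langle[B,X]\rangle|\leq\big(\sqrt M+\sqrt{M+1}\big)\|X\Psi\|\,.
$$
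On the other hand, $[B,X]=n^{-1/2}\sum'c_j$ with $c=[\,|\varphi_0\rangle\langle w|,f]$. Here $\|c\|\leq2\|f\|_\infty$ and $\bar c=(w,f\varphi_0)$. By \eqref{mean}, $|\langle[B,X]\rangle|\geq\sqrt u-8\|f\|_\infty\langle n'\rangle^{1/2}$. As $u\leq n\|f\|_\infty^2$, it follows that
$$
|\langle[B,X]\rangle|^2\geq u-16\|f\|_\infty^2\sqrt{n\langle n'\rangle}\,.
$$
Now $(\sqrt M+\sqrt{M+1})^{-2}=1-2\omega(M)\in(0,1]$, so
$$
\tfrac12\langle X^2\rangle\geq\tfrac12u-u\,\omega(M)-8\|f\|_\infty^2\sqrt{n\langle n'\rangle}\,.
$$
Add $tM$ and use \eqref{b}.
\end{proof}

\subsubsection{Second step: short distances}

The next lemma controls the number of close neighbors of a particle. An inequality of this form, with balls in place of cubes, is stated by Lieb and Loss \cite{LL}. Our proof combines the exclusion bound of \cite{DL} with a covering argument of the kind used by Lundholm and Solovej \cite{LuS}.

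\begin{lemma}\label{count}
Divide $\R^3$ into a grid of cubes of side $r$, and let $m_j$ be the number of other particles in the cube containing $x_j$. Then, on the fermionic Hilbert space,
$$
\sum_{j=1}^Nm_j^{2/3}\leq C\nu^{2/3}r^2\,T\,.
$$
\end{lemma}

\begin{proof}
Let $\Omega$ be a cube of side $L$ that is a union of grid cubes, and consider a sector with $n$ particles in $\Omega$. Each Neumann eigenfunction of $\Omega$ holds at most $\nu$ particles, and the $i$-th excited eigenvalue is at least $ci^{2/3}L^{-2}$. Therefore
\begin{equation}\label{excl}
T_\Omega\geq c\,\nu^{-2/3}n^{5/3}L^{-2}\qquad\text{if }n\geq2\nu\,.
\end{equation}
As a function of $x_j$, $m_j^{2/3}$ has norm at most $n^{2/3}r^2$ in $L^{3/2}(\Omega)$. The inequalities of H\"older and Sobolev give
\begin{equation}\label{sob}
{\sum}'m_j^{2/3}\leq Cn^{2/3}r^2\big(T_\Omega+nL^{-2}\big)\,.
\end{equation}

Group the grid cubes into cubes of side $L_0=2^kr$. Given a configuration, split a cube into eight whenever it contains more than $16\nu$ particles and its side exceeds $r$. Repeat until the process stops. Moving particles within the final cubes does not change the resulting partition. Thus configuration space is a disjoint union of products of cubes, and on each product the partition and its occupation numbers are fixed. We estimate the quadratic forms on each product separately.

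A final cube with $n>16\nu$ has side $r$. By \eqref{excl} it contributes at most $n^{5/3}\leq C\nu^{2/3}r^2T_\Omega$. For the other final cubes we use \eqref{sob}, and it remains to bound the sum of $nL^{-2}$ over them. The initial cubes that were never split contribute at most $NL_0^{-2}$. The rest contribute at most $C\nu\sum_{\rm split}L^{-2}$, where the sum runs over all cubes that were split.

Call a split cube minimal if none of its eight children was split. Every split cube contains a minimal one, so summing a geometric series gives $\sum_{\rm split}L^{-2}\leq\frac43\sum_{\rm minimal}L^{-2}$. Each minimal cube has a child, which is final, with more than $2\nu$ particles. Hence $\nu\sum_{\rm minimal}L^{-2}\leq CT$ by \eqref{excl}. Finally let $L_0\to\infty$.
\end{proof}

We now use a decomposition of the Coulomb potential of the type introduced by Fefferman and de la Llave \cite{FL}. Fix a real, radial, non-zero $h\in C_c^\infty(\{|x|<1/2\})$ with $\int h=0$, and put $h_{z,r}(x)=h((x-z)/r)$. The number $\int(h*h)(x)|x|^{-2}dx$ is positive, because $|x|^{-2}$ has a positive Fourier transform. We normalize $h$ so that this number is $4\pi$. Then, by scaling,
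\begin{equation}\label{fdl}
\frac1{|x-y|}=\int_0^\infty\frac{dr}{r^5}\int_{\R^3}h_{z,r}(x)\,h_{z,r}(y)\,dz\,.
\end{equation}
The integral with $|h|$ in place of $h$ is a constant times $|x-y|^{-1}$, which justifies the changes in the order of integration below.

Write $V=V_a^<+V_a^>$ according to whether $r<a$ or $r>a$. The pair potential $v_a$ of $V_a^>$ satisfies, with the convention $\hat f(k)=\int f(x)e^{-ik\cdot x}dx$,
\begin{equation}\label{va}
0\leq\hat v_a(k)=\int_a^\infty r\,\hat h(rk)^2\,dr\leq\frac{4\pi}{k^2}\,,\qquad v_a(0)=\frac{\|h\|_2^2}a\,.
\end{equation}

\begin{lemma}\label{uv}
For every $a>0$ we have $V_a^<\geq-Ca\,\nu^{2/5}\,T$.
\end{lemma}

\begin{proof}
Fix $z$ and $r$. Let $\Omega$ be the cube of side $r$ centered at $z$, let $f=h_{z,r}$, and put
$$
W=\sum_{i<j}e_ie_jf(x_i)f(x_j)=\tfrac12X^2-\tfrac12\sum_jf(x_j)^2\,.
$$
Since $f$ has mean zero, Lemma \ref{mode} applies with $w=f\varphi_0/\|f\varphi_0\|$ and $u=n\|h\|_2^2$. By \eqref{mean}, $\langle\sum_jf(x_j)^2\rangle\leq u+C\sqrt{n\langle n'\rangle}$. Using $n_w\leq n'$ and $b(t,u)\leq u^2/(4t)$, we obtain
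$$
t\langle n'\rangle+\langle W\rangle\geq-Cn^2/t-C\sqrt{n\langle n'\rangle}\,,
$$
and hence $2tn'+W\geq-Cn^2/t$. We also have $W\geq-Cn$, and $W=0$ if $n\leq1$. For $n\geq1$ these bounds combine to
$$
2tn'+W\geq-Cn\min\{1,(n-1)/t\}\geq-Ct^{-2/3}\,n(n-1)^{2/3}\,.
$$
Together with \eqref{gap} this shows that, in all sectors,
$$
W\geq-Ctr^2\,T_\Omega-Ct^{-2/3}\,n_\Omega(n_\Omega-1)_+^{2/3}\,.
$$
The integral over $z$ is $r^3$ times the average, over translates of a grid of side $r$, of the sum over the grid. By Lemma \ref{count},
$$
\int W\,dz\geq-Cr^5\big(t+t^{-2/3}\nu^{2/3}\big)T\,.
$$
Choose $t=\nu^{2/5}$ and integrate against $r^{-5}dr$ over $(0,a)$.
\end{proof}

Because $\hat v_a\geq0$, we have $V_a^>\geq-\frac12Nv_a(0)$. Taking $a=c\,\nu^{-2/5}$ with a small constant $c$, we obtain \eqref{apriori}.

\subsubsection{Proof of \eqref{lowersharp}, Step 1: high momenta}

Put $\lambda=\nu^{-2/5}$. After a dilation the Hamiltonian is $\lambda^{-2}(T+\lambda V)$. Since $E_q\leq0$, it suffices to consider normalized states with $\langle T+\lambda V\rangle\leq\lambda N$. By \eqref{apriori} such states satisfy
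\begin{equation}\label{kin}
\langle T\rangle\leq C\lambda N\,.
\end{equation}
Fix $\delta>0$. Constants that depend on $\delta$ are denoted by $C_\delta$.

The function $\hat v_\delta$ is integrable, and it is continuous away from the origin. So there is a real, radial $\hat g\in C_c^\infty(\R^3\setminus\{0\})$ with $\hat g^2\leq\hat v_\delta$ and $\int(\hat v_\delta-\hat g^2)\leq\delta$. Choose $k_0,k_1>0$ with $\supp\hat g\subset\{k_0<|k|<k_1\}$. The potential $v_\delta-g*g$ is of positive type and is at most $\delta$ at the origin. Combining this with Lemma \ref{uv} for $a=\delta$ and with \eqref{kin}, we get
\begin{equation}\label{square}
\lambda\langle V\rangle\geq\frac\lambda2\Big\langle\int\Big(\sum_je_jg(y-x_j)\Big)^2dy\Big\rangle-\frac\lambda2N\|g\|_2^2-C\delta\lambda N\,.
\end{equation}

Divide $\R^3$ into cubes $\Omega$ of side $\ell=\lambda^{-1/4}$. Let $\varphi_{\Omega,k}$, with $k\in(\pi/\ell)\{0,1,\dots\}^3$, be the normalized Neumann eigenfunctions of $\Omega$. They are products of cosines, and we extend them by zero. If $n_{\Omega,k}$ is the occupation number of $\varphi_{\Omega,k}$, then $T=\sum_{\Omega,k}k^2n_{\Omega,k}$ as forms on $H^1$. Let $T^>$ be the part of this sum with $|k|\geq k_0$.

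Put $f_{\Omega,k}=\sqrt\lambda\,g*\varphi_{\Omega,k}$ and $X_{\Omega,k}=\sum_je_jf_{\Omega,k}(x_j)$. By Bessel's inequality, the first term on the right side of \eqref{square} is at least $\frac12\sum_{\Omega,k}\langle X_{\Omega,k}^2\rangle$.

Fix $\Omega$ and a sector with $n$ particles in $\Omega$, and put $\sigma=\lambda n\ell^{-3}$. For each of the at most $C_\delta\ell^3$ modes with $k_0\leq|k|\leq k_1$ we apply Lemma \ref{mode} with $w=\varphi_{\Omega,k}$, $f=f_{\Omega,k}$ and $t=k^2$. Clearly $\|f\|_\infty^2\leq C_\delta\lambda\ell^{-3}$. Uniformly in $k$,
$$
\int w(x)w(x-z)\,dx=\prod_{i=1}^3\cos(k_iz_i)+O(|z|/\ell)\,.
$$
Since $g$ is a radial Schwartz function, $(w,g*w)=\hat g(k)+O(1/\ell)$. Therefore
$$
|u-\sigma\hat g(k)^2|\leq C_\delta\,\sigma/\ell\,.
$$
By \eqref{bprop}, $\frac12u-b(t,u)$ is Lipschitz in $u$ with constant $\frac12$. Also by \eqref{bprop}, the function $k\mapsto\frac12\sigma\hat g(k)^2-b(k^2,\sigma\hat g(k)^2)$ is Lipschitz with constant $C_\delta\sigma$, and it is supported in $\supp\hat g$. We may thus replace the sum over $k$ by an integral, with the result
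$$
\sum_{|k|\geq k_0}\big\langle k^2n_{\Omega,k}+\tfrac12X_{\Omega,k}^2\big\rangle\geq\frac\lambda2n\|g\|_2^2-\ell^3F(\sigma)-C_\delta\lambda\Big(\frac n\ell+\sqrt{n\langle n'\rangle}\Big)\,,
$$
where
$$
F(\sigma)=\int b\big(k^2,\sigma\hat g(k)^2\big)\frac{dk}{(2\pi)^3}\,.
$$
By \eqref{gap}, $\sqrt{n\langle n'\rangle}\leq n/\ell+\ell^3\langle T_\Omega\rangle$. We sum over sectors and cubes, and use \eqref{kin}, \eqref{square} and $\lambda\ell^3=\ell^{-1}=\lambda^{1/4}$. The terms with $\|g\|_2^2$ cancel. With $\sigma_\Omega=\lambda n_\Omega\ell^{-3}$ we arrive at
\begin{equation}\label{high}
\langle T^>+\lambda V\rangle\geq-\Big\langle\sum_\Omega\ell^3F(\sigma_\Omega)\Big\rangle-\big(C\delta+C_\delta\lambda^{1/4}\big)\lambda N\,.
\end{equation}
For later use we note that, by \eqref{bprop}, \eqref{foldy} and \eqref{va},
\begin{equation}\label{F}
F(0)=F'(0)=0\,,\qquad0\leq F',F''\leq C_\delta\,,\qquad F(\sigma)\leq I_0\,\sigma^{5/4}\,.
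\end{equation}

\subsubsection{Proof of \eqref{lowersharp}, Step 2: low momenta}

Let $S=e^{\ell^2\Delta}$. We claim that
\begin{equation}\label{low}
T-T^>\geq\sum_{j=1}^N(-S\Delta S)_j-3\kappa_\ell\,T\,,
\end{equation}
where $\kappa_\ell\to0$ as $\ell\to\infty$ for fixed $\delta$.

The vector fields $1_\Omega\nabla\varphi_{\Omega,k}$ with $|k|\geq k_0$, where the gradient is taken inside $\Omega$, are mutually orthogonal. Let $\Pi$ be the projection in $L^2(\R^3;\C^3)$ onto their closed span. The one-particle forms of $T^>$ and $T-T^>$ are $\|\Pi\nabla\psi\|^2$ and $\|(1-\Pi)\nabla\psi\|^2$. With $\kappa_\ell=\|S\Pi\|\leq1$ we have
$$
\|\nabla S\psi\|\leq\|(1-\Pi)\nabla\psi\|+\kappa_\ell\|\nabla\psi\|\,,
$$
and squaring gives \eqref{low}.

To see that $\kappa_\ell\to0$, rescale $\Omega$ to the unit cube. There $\Pi$ becomes the projection onto the modes with $|k|\geq k_0\ell$, which tends to zero strongly. By Rellich's theorem it tends to zero in norm as a map from $H^1$ to $L^2$. Summing over the cubes, we find $\|\Pi Y\|^2\leq o(1)(\|Y\|^2+\ell^2\|\nabla Y\|^2)$ for all vector fields $Y\in H^1(\R^3;\C^3)$. Since $\|S\|\leq1$ and $\ell\|\nabla S\|\leq1$, this gives $\kappa_\ell=\|\Pi S\|\to0$.

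\subsubsection{Proof of \eqref{lowersharp}, Step 3: linearization}

The right side of \eqref{high} is a nonlinear function of the random densities $\sigma_\Omega$. Jensen's inequality goes the wrong way, so we cannot replace them by their means. As in \cite{BFL}, we trade the nonlinearity for a one-body potential. We let a few of the particles generate this potential for the others, an idea that goes back to \cite{Le,LYau}.

Let $\mathcal S\subset\{1,\dots,N\}$ contain each index independently with probability $\sqrt\lambda$, and let $\mathbb E$ denote the average over $\mathcal S$. Put
$$
\sigma'_\Omega=\sqrt\lambda\,\ell^{-3}\,\#\{j\in\mathcal S:\ x_j\in\Omega\}\,.
$$
Then $\mathbb E\sigma'_\Omega=\sigma_\Omega$ and $\mathbb E(\sigma'_\Omega-\sigma_\Omega)^2\leq\sqrt\lambda\,\ell^{-3}\sigma_\Omega$. Define step functions $U$ and $R$ on $\R^3$ by
$$
U=F'(\sigma'_\Omega)\,,\qquad R=\sigma'_\Omega F'(\sigma'_\Omega)-F(\sigma'_\Omega)\qquad\text{on }\Omega\,.
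$$
They have compact support and depend only on the particles in $\mathcal S$. By \eqref{F} we have $0\leq U\leq C_\delta$ and, on $\Omega$ and for all $s\geq0$,
\begin{equation}\label{tangent}
Us-R\leq F(s)\leq Us-R+C_\delta(s-\sigma'_\Omega)^2\,.
\end{equation}
We use the second inequality with $s=\sigma_\Omega$. Since $\mathbb E|\mathcal S|=\sqrt\lambda N$, it gives, for every configuration,
\begin{equation}\label{sample}
\sum_\Omega\ell^3F(\sigma_\Omega)\leq\mathbb E\Big[\lambda\sum_{j\notin\mathcal S}U(x_j)-\int R\,dx\Big]+C_\delta\sqrt\lambda\;\lambda N\,.
\end{equation}

Now fix $\mathcal S$ and the positions and spins of the particles in $\mathcal S$. Normalize the wave function in the remaining variables, and let $\gamma$ be its one-particle density matrix, summed over spins and charges. The Pauli principle gives $0\leq\gamma\leq\nu$, and $\tr\gamma\leq N$. The operator $\tilde\gamma=S\gamma S$ satisfies the same constraints. Because $(1-S)^2\leq-\ell^2\Delta$, we have
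$$
\|\gamma-\tilde\gamma\|_1\leq2\ell\sqrt{N\tr(-\Delta)\gamma}\,.
$$
By the first inequality in \eqref{tangent} and by \eqref{F}, $\lambda U\rho_{\tilde\gamma}-R\leq I_0(\lambda\rho_{\tilde\gamma})^{5/4}$ pointwise. Hence \eqref{scaling} implies
$$
\tr(-S\Delta S-\lambda U)\gamma+\int R\,dx\geq\lambda^2\nu^{7/5}J(N/\nu)-C_\delta\lambda\ell\sqrt{N\tr(-\Delta)\gamma}\,.
$$
We average this over the fixed variables and over $\mathcal S$. By the Schwarz inequality and \eqref{kin}, the average of the error term is at most $C_\delta\,\ell\sqrt\lambda\;\lambda N=C_\delta\lambda^{1/4}\lambda N$.

We combine this with \eqref{high}, \eqref{low} and \eqref{sample}, dropping the non-negative terms $(-S\Delta S)_j$ with $j\in\mathcal S$. The result is
$$
\langle T+\lambda V\rangle\geq\lambda^2\nu^{7/5}J(N/\nu)-\big(C\delta+C\kappa_\ell+C_\delta\lambda^{1/4}\big)\lambda N\,.
$$
Multiply by $\lambda^{-2}$. For $q$ large, depending only on $\delta$, the parenthesis is at most $2C\delta$. Since $\delta$ is arbitrary, Proposition \ref{lower} is proved. \qed

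\subsection{The upper bound}

\subsubsection{Introduction}

The construction in \cite{So,BFL} requires a condensate, which the electrons and holes cannot form. However, the fermionic state we have in mind fills the same orbitals once for each charge and spin. We call the collection of all particles with a given charge and spin a \emph{molecule}. The molecules are distinguishable, so we are free to choose a wave function that is symmetric in those of equal charge. They then form a Bose gas, and this gas is condensed. We follow the scheme of \cite[Sec.~2.2]{BFL} with $L^2(\R^3)$ replaced by the state space of a molecule.

\subsubsection{First step}

Put $\hbar=\nu^{-1/5}$. After a dilation the Hamiltonian is $\hbar^{-2}(T+\hbar V)$. In view of (c) we fix
$$
\gamma=\sum_{i=1}^D\theta_i|\psi_i\rangle\langle\psi_i|\,,\qquad0<\theta_i\leq1\,,\qquad\sum_i\theta_i\leq m\,,
$$
with real, orthonormal $\psi_i\in C_c^\infty(\R^3)$, and we write $\rho=\rho_\gamma$. The state space of a molecule and the condensate wave function are
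$$
\mathcal K=\bigoplus_{I\subset\{1,\dots,D\}}\ \bigwedge^{|I|}L^2(\R^3)\,,\qquad
\Phi=\bigoplus_I\Big(\prod_{i\in I}\theta_i\prod_{i\notin I}(1-\theta_i)\Big)^{1/2}\bigwedge_{i\in I}\psi_i\,.
$$
The vector $\Phi$ is real and normalized. Its one-particle density matrix is $\gamma$, and its pair density is $\rho(x)\rho(y)-\gamma(x,y)^2$. The energy of a single molecule is the operator
$$
\mathsf h=-\sum_a\Delta_a+\hbar\sum_{a<a'}|x_a-x_{a'}|^{-1}\qquad\text{on }\mathcal K\,.
$$
For a function $f$ on $\R^3$, let $[f]$ denote multiplication by $\sum_af(x_a)$ on $\mathcal K$.

Let $\mathcal F$ be the bosonic Fock space over $\mathcal K\otimes\C^2$, where the two basis vectors of $\C^2$ label the charge. Let $\mathcal H$ be the operator $T+\hbar V$ for all particles in all molecules, acting in $\mathcal F$. It commutes with the number of molecules of each charge and each type $I$. We denote by $\mathcal M_\pm$ and $\mathcal N_\pm$ the numbers of molecules and of particles of charge $\pm1$.

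\begin{proposition}\label{grand}
Let $0<\eta<1$. There are normalized $\Psi_\hbar\in\mathcal F$ such that
\begin{equation}\label{g1}
\limsup_{\hbar\to0}\hbar^5(\Psi_\hbar,\mathcal H\Psi_\hbar)\leq\mathcal E[(1-\eta)\gamma]+\eta
\end{equation}
and
\begin{equation}\label{g2}
\big\|\big(\mathcal M_\pm-(1-\eta)q\big)\Psi_\hbar\big\|+\big\|\big(\mathcal N_\pm-(1-\eta)q\tr\gamma\big)\Psi_\hbar\big\|\leq C\hbar^{-3}\,.
\end{equation}
\end{proposition}

Here and in the rest of this section, constants may depend on $\gamma$, $m$ and $\eta$.

\subsubsection{From Proposition \ref{grand} to Proposition \ref{upper}}

The passage to fixed particle numbers follows \cite{So,BFL}. Let $\chi$ be the projection onto the subspace where $\mathcal M_\pm\leq q$ and $\mathcal N_\pm\leq N_\pm$ for both signs. Since $q=\hbar^{-5}/2$ and $N_\pm/q\to m\geq\tr\gamma$, \eqref{g2} and Chebyshev's inequality give $\|(1-\chi)\Psi_\hbar\|^2\leq C\hbar^4$.

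On the range of $\chi$, facts (a) and (b) show that $\hbar^{-2}\mathcal H\geq E_q(N_+,N_-)$. On all of $\mathcal F$, (b) and \eqref{apriori} show that $\hbar^{-2}\mathcal H\geq-C\mathcal N^{7/5}$, where $\mathcal N=\mathcal N_++\mathcal N_-$. Using $E_q\leq0$ and H\"older's inequality, we obtain
$$
\hbar^{-2}(\Psi_\hbar,\mathcal H\Psi_\hbar)\geq E_q(N_+,N_-)-C\|\mathcal N\Psi_\hbar\|^{7/5}\,\|(1-\chi)\Psi_\hbar\|^{3/5}\,.
$$
By \eqref{g2} we have $\|\mathcal N\Psi_\hbar\|\leq C\nu$, so the last term is $o(\nu^{7/5})$. Since $\hbar^{-7}=\nu^{7/5}$, \eqref{g1} gives
$$
\limsup\nu^{-7/5}E_q(N_+,N_-)\leq\mathcal E[(1-\eta)\gamma]+\eta\,.
$$
Let $\eta\to0$ and take the infimum over $\gamma$. \qed

\subsubsection{Proof of Proposition \ref{grand}, Step 1}

Let $\mathsf s=(1,1)/\sqrt2$ and $\mathsf t=(1,-1)/\sqrt2$. With $h_{z,r}$ from \eqref{fdl}, define a non-negative form on $\mathcal K$ by
$$
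\mathsf K=\int_0^\infty\frac{dr}{r^5}\int_{\R^3}\big|[h_{z,r}]\Phi\big\rangle\big\langle[h_{z,r}]\Phi\big|\,dz\,.
$$

\begin{lemma}\label{trial}
Let $n>0$ and $\phi=\sqrt n\,\Phi\otimes\mathsf s$. Let $\Lambda\geq0$ be a real trace class operator on $\mathcal K$ with $\tr\mathsf h\Lambda<\infty$. Then there is a normalized $\Psi\in\mathcal F$ such that
\begin{equation}\label{t1}
(\Psi,\mathcal H\Psi)=n(\Phi,\mathsf h\Phi)+\tr\mathsf h\Lambda-\hbar n\tr\mathsf K\,\omega(\Lambda)\,.
\end{equation}
Moreover, the second quantization $d\Gamma(c)$ of any bounded self-adjoint operator $c$ on $\mathcal K\otimes\C^2$ satisfies
\begin{equation}\label{t2}
\big\|\big(d\Gamma(c)-(\phi,c\phi)\big)\Psi\big\|\leq C\|c\|\,(1+\|\Lambda\|)\big(1+\sqrt n+\tr\Lambda\big)\,.
\end{equation}
\end{lemma}

\begin{proof}
Write $\mathcal F=\mathcal F(\mathcal K\otimes\mathsf s)\otimes\mathcal F(\mathcal K\otimes\mathsf t)$. In the first factor we take the coherent state of $\phi$. For the second factor, write $\Lambda=\sum_\alpha\sinh^2(s_\alpha)|\zeta_\alpha\rangle\langle\zeta_\alpha|$ with $s_\alpha\geq0$ and real, orthonormal $\zeta_\alpha$. As in \cite{So}, we take the squeezed state
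$$
\prod_\alpha(\cosh s_\alpha)^{-1/2}\exp\big(-\tfrac12\tanh(s_\alpha)\,a^*(\zeta_\alpha)^2\big)|0\rangle\,.
$$
This state is quasi-free. For real $\xi\in\mathcal K$ it satisfies
$$
\langle a^*(\xi)a(\xi)\rangle=(\xi,\Lambda\xi)\,,\qquad\langle a(\xi)^2\rangle=-\big(\xi,\sqrt{\Lambda(\Lambda+1)}\,\xi\big)\,.
$$
The operator $d\Gamma(\mathsf h\otimes1)$ yields the first two terms in \eqref{t1}. By Wick's theorem its product with the number operator also has finite expectation, so the Coulomb interactions are absolutely integrable.

By \eqref{fdl}, the interaction between different molecules is
$$
\frac\hbar2\int_0^\infty\frac{dr}{r^5}\int:\!d\Gamma\big([h_{z,r}]\otimes\sigma_3\big)^2\!:\,dz\,,
$$
where the colons denote normal ordering and $\sigma_3={\rm diag}(1,-1)$. The matrix $\sigma_3$ interchanges $\mathsf s$ and $\mathsf t$. Taking the expectation in the coherent state therefore turns the integrand into $n:\!(a(\xi)+a^*(\xi))^2\!:$ with $\xi=[h_{z,r}]\Phi$. In the squeezed state this has expectation $-2n(\xi,\omega(\Lambda)\xi)$, which proves \eqref{t1}.

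Conjugation with the Weyl operator of $\phi$ turns $d\Gamma(c)-(\phi,c\phi)$ into $d\Gamma(c)+a(c\phi)+a^*(c\phi)$, acting on the squeezed state. The linear terms give a vector of norm at most $2\|c\|\sqrt{n(1+\|\Lambda\|)}$. The square of the number operator has expectation $(\tr\Lambda)^2+2\tr\Lambda(\Lambda+1)$ in the squeezed state. This proves \eqref{t2}.
\end{proof}

\subsubsection{Proof of Proposition \ref{grand}, Step 2}

It remains to choose $\Lambda$. We first transplant one-particle functions to $\mathcal K$. Let $\mathcal O=\{\rho>0\}$, and for $f\in L^2(\mathcal O)$ put
$$
\Xi f=\Big([f\rho^{-1/2}]-\int f\rho^{1/2}\,dx\Big)\Phi\,.
$$
The formula for the pair density of $\Phi$ gives
$$
\|\Xi f\|^2=\|f\|^2-\iint\overline{f(x)}\,\frac{\gamma(x,y)^2}{\sqrt{\rho(x)\rho(y)}}\,f(y)\,dx\,dy\leq\|f\|^2\,,
$$
because the pointwise square of a positive semi-definite kernel is positive semi-definite. We set $\Xi=0$ on $L^2(\R^3\setminus\mathcal O)$. Then $\Xi$ is a contraction from $L^2(\R^3)$ to $\mathcal K$.

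\medskip

\emph{Choice of $\Lambda$.} Let $M(p,y)\geq0$ be continuous, even in $p$, and compactly supported in $(\R^3\setminus\{0\})\times\mathcal O$. Let $G\in C_c^\infty(\R^3)$ be real and normalized, with support so small that $y+\supp G\subset\mathcal O$ whenever $(p,y)\in\supp M$. Put $\rho_G(y)=\int\rho(x)G(x-y)^2dx$. We can arrange that
\begin{equation}\label{choice}
\iint\Big(p^2M-(1-\eta)\frac{4\pi\rho_G(y)}{p^2}\,\omega(M)\Big)\frac{dp\,dy}{(2\pi)^3}\leq-I_0\int\big((1-\eta)\rho\big)^{5/4}dx+\eta\,.
\end{equation}
Indeed, take for $M$ the maximizer in \eqref{b} for $t=p^2$ and $u=4\pi(1-\eta)\rho(y)/p^2$, multiplied by a cutoff that equals one on a large compact set. Then let $G^2$ approach the delta function, and use \eqref{foldy}. From now on $M$ and $G$ are fixed.

Define
$$
G_{p,y}(x)=e^{ip\cdot x/\hbar}G(x-y)\,,\qquad\xi_{p,y}=\Xi\,G_{p,y}\,,
$$
and
$$
\Lambda=\iint M(p,y)\,|\xi_{p,y}\rangle\langle\xi_{p,y}|\,\frac{dp\,dy}{(2\pi\hbar)^3}\,.
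$$
This operator is real, since $M$ is even in $p$. The coherent states $G_{p,y}$ resolve the identity and $\Xi$ is a contraction. Hence $\Lambda=Z^*MZ$, where $(Z\zeta)(p,y)=(\xi_{p,y},\zeta)$ is a contraction into $L^2$ of phase space. In particular, $\|\Lambda\|\leq\max M$ and $\tr\Lambda\leq C\hbar^{-3}$.

Let $\Psi_\hbar$ be the state of Lemma \ref{trial} with this $\Lambda$ and with $n=(1-\eta)\nu$. Then \eqref{g2} follows from \eqref{t2}.

The function $\omega$ is operator monotone on $[0,\infty)$, as can be seen from $\omega(M)=\pi^{-1}\int_0^1M(M+s)^{-1}\sqrt{(1-s)/s}\,ds$. Hansen's inequality \cite{H} states that a non-negative operator monotone function satisfies $\omega(Z^*MZ)\geq Z^*\omega(M)Z$ for every contraction $Z$ and bounded $M\geq0$. It plays the role of the operator Berezin--Lieb inequality in \cite{So,BFL}. Since $\mathsf K\geq0$, \eqref{t1} gives
\begin{equation}\label{energy}
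(\Psi_\hbar,\mathcal H\Psi_\hbar)\leq n(\Phi,\mathsf h\Phi)+\iint\Big(M\,(\xi_{p,y},\mathsf h\xi_{p,y})-\hbar n\,\omega(M)\,(\xi_{p,y},\mathsf K\xi_{p,y})\Big)\frac{dp\,dy}{(2\pi\hbar)^3}\,.
\end{equation}
The estimates below are uniform for $(p,y)\in\supp M$ as $\hbar\to0$.

\medskip

\emph{The one-molecule energy.} By Hardy's inequality, the repulsion in $\mathsf h$ is at most $C\hbar(1-\sum_a\Delta_a)$. Thus $(\Phi,\mathsf h\Phi)=\tr(-\Delta)\gamma+O(\hbar)$. In the gradient of $\xi_{p,y}$, the terms in which the derivative falls on $\Phi$ are bounded in norm. The remaining terms have squared norm $\int|\nabla(G_{p,y}\rho^{-1/2})|^2\rho=\hbar^{-2}p^2+O(1)$. Hence
\begin{equation}\label{e1}
(\xi_{p,y},\mathsf h\xi_{p,y})=\hbar^{-2}\big(p^2+o(1)\big)\,.
\end{equation}

\medskip

\emph{The interaction.} For real $f$, the formula for the pair density gives $([f]\Phi,\xi_{p,y})=\int f\tau\,dx$, where
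$$
\tau(x)=\rho(x)^{1/2}G_{p,y}(x)-\int\gamma(x,x')^2\rho(x')^{-1/2}G_{p,y}(x')\,dx'\,.
$$
By \eqref{fdl}, $(\xi_{p,y},\mathsf K\xi_{p,y})=\iint\overline{\tau(x)}\tau(x')|x-x'|^{-1}dx\,dx'$. The second term in $\tau$ is supported in a fixed compact set. Two integrations by parts show that it is $O(\hbar^2)$, since $|p|$ is bounded away from zero. The first term is $e^{ip\cdot x/\hbar}$ times a function in $C_c^\infty$ with squared norm $\rho_G(y)$, so its Fourier transform decays rapidly away from $p/\hbar$. Therefore
\begin{equation}\label{e2}
(\xi_{p,y},\mathsf K\xi_{p,y})=\hbar^2\Big(\frac{4\pi\rho_G(y)}{p^2}+o(1)\Big)\,.
\end{equation}

Insert \eqref{e1}, \eqref{e2} and $n=(1-\eta)\hbar^{-5}$ into \eqref{energy}, and use \eqref{choice}. This gives \eqref{g1}. The proofs of Proposition \ref{grand} and of Theorem \ref{main} are complete. \qed

\appendix

\section{Proof of Theorem \ref{main2}}

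We begin with \eqref{window}, which also shows that $\eps_*$ is finite.

For the upper bound, let $\rho>0$ be a constant and let $\chi\in C_c^\infty(\R^3)$ with $0\leq\chi\leq1$. Put $\chi_L=\chi(\cdot/L)$ and
$$
\gamma=\chi_L\,1\big(-\Delta\leq(6\pi^2\rho)^{2/3}\big)\,\chi_L\,.
$$
Then $0\leq\gamma\leq1$, $\rho_\gamma=\rho\chi_L^2$, and $\tr(-\Delta)\gamma=K\rho^{5/3}\|\chi_L\|_2^2+\rho\|\nabla\chi_L\|_2^2$. In the quotient $\mathcal E[\gamma]/\tr\gamma$ we let $L\to\infty$ and then let $\chi$ approach the indicator function of a ball. This gives $\eps_*\leq K\rho^{2/3}-I_0\rho^{1/4}$, and hence $\eps_*\leq\eps_\TF$.

For the lower bound we linearize once more. Let $0\leq\gamma\leq1$ have finite trace and finite kinetic energy, and put
$$
U=\tfrac54I_0\,\rho_\gamma^{1/4}\,,\qquad\kappa=4^45^{-5}I_0^{-4}\,.
$$
Then $I_0\rho_\gamma^{5/4}=U\rho_\gamma-\kappa U^5$. Consequently, for $\mu>0$,
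\begin{equation}\label{lin}
\mathcal E[\gamma]+\mu\tr\gamma\geq-\tr(-\Delta-U+\mu)_-+\kappa\int U^5\,dx\,.
\end{equation}
We use the sharp Lieb--Thirring inequality of Laptev and Weidl \cite{LW} for the moment $3/2$. In three dimensions it states that
$$
\tr(-\Delta-W)_-^{3/2}\leq\frac1{64\pi}\int W_+^3\,dx\,.
$$
We also use the elementary bounds, valid for $x\geq0$ and $s>0$,
$$
(x-s)_+\leq\frac{2}{3\sqrt{3s}}\,x^{3/2}\,,\qquad(x-s)_+^3\leq\frac{108}{3125}\,\frac{x^5}{s^2}\,.
$$
Apply the first, with $s=\mu/5$, to the absolute values of the negative eigenvalues of $-\Delta-U+4\mu/5$. Apply the second, with $s=4\mu/5$, to $U$. We obtain
$$
\tr(-\Delta-U+\mu)_-\leq\frac{2\sqrt5}{3\sqrt{3\mu}}\,\frac1{64\pi}\int\big(U-\tfrac45\mu\big)_+^3\,dx\leq\frac{3\sqrt{15}}{16000\,\pi}\,\mu^{-5/2}\int U^5\,dx\,.
$$
Thus the right side of \eqref{lin} is non-negative if $\mu^{5/2}=3\sqrt{15}/(16000\,\pi\kappa)$, and for this $\mu$ we have $\eps_*\geq-\mu$. By \eqref{tf}, $|\eps_\TF|^{5/2}=1/(480\,\pi^2\kappa)$. Therefore
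$$
\big(\mu/|\eps_\TF|\big)^{5/2}=\frac{9\sqrt{15}\,\pi}{100}\,,
$$
which proves \eqref{window}.

Finally, the limit $\eps_q$ exists by subadditivity and \eqref{order}. For each $q$ choose $n_q\geq q^2$ with $|E_q(n_q,n_q)/(2n_q)-\eps_q|\leq1$. Then $m_q=n_q/q\to\infty$, and \eqref{sharp} gives
$$
\nu^{-2/5}\eps_q=(1+o(1))\,\frac{J(m_q)}{m_q}+o(1)\longrightarrow\eps_*\,.
$$
This completes the proof of Theorem \ref{main2}. \qed

\end{document}
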